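\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bs}{\backslash}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
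\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Large centralizers obstruct compact locally homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G/H$ be a homogeneous space of a real linear algebraic group, with an invariant volume form. We show that a large centralizer of $H$ prevents $G/H$ from being the local model of a compact manifold, complete or not. Neither $G$ nor $H$ has to be reductive. For instance, no compact manifold is locally modelled on $SL(n,\R)/SL(m,\R)$ if $m\geq 2$ and $n-m\geq 3$. This was previously known under the further assumption $n\geq 2m$. The proof combines a refinement of Morita's cohomological obstruction with measure rigidity.
\end{abstract}

\section{Introduction}

A manifold is \emph{locally modelled} on a homogeneous space $G/H$ if it has an atlas with values in $G/H$ whose transition maps come from a locally constant $G$-valued cocycle. The basic examples are the Clifford--Klein forms $\Gamma\bs G/H$, with $\Gamma$ discrete and acting properly and freely. In general, however, the holonomy need not be discrete and the developing map need not be a covering. We are concerned with the following question.

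\begin{prob}[Kobayashi \cite{Kob89}]\label{prob}
For which $G/H$ is there a compact manifold locally modelled on $G/H$?
\end{prob}

Strong obstructions to compact Clifford--Klein forms have been found recently \cite{Mor17,KT,KMT}, but they rely on the properness of the action of $\Gamma$. Two general methods are available without it. The first is cohomological. It goes back to \cite{KO,BL}, and Morita \cite[Th.~1.2]{Mor} gave it the following form. Let $H$ be connected, with maximal compact subgroup $K_H$ and codimension $N$. If $G/H$ locally models a compact manifold, then an invariant volume form on $G/H$ has a nonzero class in $H^N(\g,\fk_H;\R)$. The second method, due to Labourie, Mozes and Zimmer \cite{Zim,LMZ}, uses the dynamics of the centralizer of $H$. We combine the two and reach spaces to which neither applied.

The Lie algebra of a group is denoted by the corresponding German letter. By a real algebraic group we mean an open subgroup of the group of real points of a linear algebraic group over $\R$. Its real rank is the dimension of a maximal split torus. Our main result is the following.

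\begin{thm}\label{thm:main}
Let $G$ be a real algebraic group and $H$ a real algebraic subgroup of codimension $N$ such that $(\Lambda^N(\g/\h)^\ast)^\h\neq 0$.

\textup{(1)} Suppose that the centralizer $\z_\g(\h)$ contains a simple subalgebra $\fl$ of real rank at least two. Let $\fj$ be the ideal of $\g$ generated by $\fl$ and $J$ the corresponding connected subgroup. Assume that $\g/\fj$ has no simple subalgebra of real rank at least two. If $H\cap J$ is noncompact, then no compact manifold is locally modelled on $G/H$.

\textup{(2)} Suppose that $\g$ is simple and that $\h$ contains a noncompact simple subalgebra. If $\rank_\R Z_G(H)>\rank_\R H$, then no compact manifold is locally modelled on $G/H$.
\end{thm}

For simple $\g$ we have $\fj=\g$, and (1) settles Problem~\ref{prob} for these spaces. If $H$ is unimodular and centralized by a simple group of higher rank, then \emph{$G/H$ locally models a compact manifold if and only if $H$ is compact}. The ``if'' part is Borel's theorem \cite{Bor}. Examples are given in Sections~7 and~8.

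The proof of (1) has two parts. In Section~3 we refine Morita's theorem so that it takes the holonomy into account, and deduce that a holonomy group in general position must be large. In Section~4 we use dynamics to show that the holonomy of a finite cover is in general position. The use of cocycle superrigidity is Zimmer's idea, and Constantine \cite{Con} combined it with Ratner's theorem for Clifford--Klein forms. The new steps are Propositions~\ref{prop:transitive} and~\ref{prop:cover}, which take the place of completeness. Earlier results are discussed in Section~6.

For simple $G$ and noncompact reductive $H$, one would like the noncompactness of $Z_G(H)$ alone to be an obstruction. We do not prove this. In particular we leave open $SL(n,\R)/SL(m,\R)$ for $n-m=1$, and for $n-m=2$ with $m\geq3$.

\section{Preliminaries}

Let $M$ be a compact connected manifold locally modelled on $G/H$. Passing to a finite cover, we assume that $H$ is connected \cite[Lem.~3.1]{Mor}. Then $G/H$ has an invariant volume form $\Phi$, which induces one on $M$. We may also assume that $G$ is the full group of real points.

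The bundle $G\to G/H$ induces a principal $H$-bundle $P\to M$. Let $\tilde P$ be its pullback to the universal cover $\tilde M$. There are a holonomy homomorphism $\rho:\pi_1(M)\to G$ and a local diffeomorphism $D:\tilde P\to G$ with $D(\gamma xh)=\rho(\gamma)D(x)h$. The map $D$ lifts the developing map $\tilde M\to G/H$.

Each $Z\in\g$, viewed as a left-invariant vector field, defines a vector field on $P$, which may be incomplete. We write $x\exp Z$ for the image of $x$ under its time-one map, when this is defined. This map has an open domain, is injective, and carries the field $W$ to the field $\Ad(\exp Z)^{-1}W$. If $W$ is complete, then
\begin{equation}\label{eq:comm}
(x\exp Z)\exp W=(x\exp W)\exp(\Ad(\exp W)^{-1}Z),
\end{equation}
and each side is defined whenever the other is.

A subalgebra $\s\subset\g$ defines a foliation of $P$, whose leaves we call \emph{$\s$-leaves}. A nonzero $w\in\Lambda^{\dim\s}\s$ defines a volume on each of them. The fields in $\z_\g(\h)$ are $H$-invariant, so they descend to $M$ and are complete. Hence a subalgebra of $\z_\g(\h)$ integrates to an action on $P$ commuting with $H$. If the subalgebra acts trace-freely on $\g/\h$, the induced action on $M$ preserves the volume.

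We shall use three known results.

\begin{fact}[Whitehead's lemma and \cite{NR}]\label{fact:rigid}
Let $\phi_n:\fl\to\ft$ be homomorphisms of real Lie algebras converging to $\phi$, with $\fl$ semisimple. Then $\phi_n=e^{\ad W_n}\circ\phi$ for large $n$, where $W_n\to0$ in $\ft$.
\end{fact}

\begin{fact}[{Zimmer; Fisher--Margulis \cite[Th.~1.3]{FM}}]\label{fact:FM}
Let $L$ be a simply connected simple Lie group of real rank at least two, acting ergodically on a standard probability space $(X,\mu)$ and preserving $\mu$. Let $\alpha$ be a Borel cocycle with values in the real points of a linear algebraic group, bounded on $F\times X$ for every compact $F\subset L$. Then $\alpha$ is cohomologous to $(l,x)\mapsto\sigma(l)c(l,x)$, where $\sigma$ is a continuous homomorphism and $c$ takes values in a compact subgroup centralizing $\sigma(L)$.
\end{fact}

\begin{fact}[Onishchik; Demazure \cite{Dem}]\label{fact:Dem}
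Let $Q'$ be a proper parabolic subgroup of a complex simple adjoint group $G'$. The identity component $\Aut_0(G'/Q')$ of the automorphism group is simple. It equals $G'$ if $G'/Q'$ has Picard number at least two, that is, if $Q'$ is not maximal.
\end{fact}

\section{A cohomological obstruction involving the holonomy}

We start from a relative version of \cite[Th.~1.2]{Mor}, whose proof is essentially Morita's. It holds for every Lie group $G$.

\begin{prop}\label{prop:relative}
Suppose that the holonomy of $M$ lies in a subgroup $T\subset G$ and that its developing image lies in a $T$-invariant open set $\mathcal V\subset G/H$. Let $p:E\to\mathcal V$ be a smooth $T$-equivariant fibre bundle with contractible fibres. Then $p^\ast\Phi$ is not the differential of a $T$-invariant form.
\end{prop}

\begin{proof}
Pull $E$ back to $\tilde M$ and divide by $\pi_1(M)$. The resulting bundle over $M$ has a smooth section. This section would pull an invariant primitive of $p^\ast\Phi$ back to a primitive of the volume form of $M$.
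\end{proof}

Let $a\in\z_\g(\h)$ belong to the Lie algebra of a split torus. Let $C$ be its centralizer in $G$, so that $H\subset C$. Let $\fu^+$ and $\fu^-$ be the sums of the positive and of the negative eigenspaces of $\ad a$. Put $U^\pm=\exp\fu^\pm$ and $Q^\pm=C\ltimes U^\pm$.

\begin{prop}\label{prop:transitive}
Suppose that the holonomy of $M$ lies in an algebraic subgroup $T\subset G$, that $1\in D(\tilde P)$, and that
\[
\ft+\Ad(g)\q^+=\g=\ft+\Ad(g)\q^-\qquad(g\in D(\tilde P)).
\]
Then $\ft_\C+\Ad(g)\fc_\C=\g_\C$ for every $g$ in the identity component of $G_\C$.
\end{prop}

\begin{proof}
Write $Q,U$ for $Q^+,U^+$. Every double coset $TgQ$ with $g\in D(\tilde P)$ is open. Since $\tilde P$ is connected, $D(\tilde P)\subset TQ$.

Take a Levi decomposition $T\cap Q=R\ltimes V$, with $R$ reductive and $V$ unipotent. Both $R$ and $RU\cap C$ are Levi subgroups of $RU$, so they are conjugate under $U$. Thus $R$ fixes a point $y\in Q/C$. The orbit $Y=(T\cap Q)y=Vy$ is contractible. We claim that it is open in $Q/C\cong U$.

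Consider
\[
E=\{[g,u]\in TQ\times_HU: guC\in Ty\},\qquad p_t[g,u]=g\exp(t\log u)H .
\]
The maps $p_t:E\to G/H$ are well defined because $H$ normalizes $U$, and they are $T$-equivariant. Since $Ty\cap(Q/C)=Y$, the map $p_0$ is a fibre bundle over $TQ/H$ with fibre $Y$. If $Y$ is not open, then $Ty$ has positive codimension in $G/C$, and so $p_1^\ast\Phi=0$. The homotopy formula then gives a $T$-invariant primitive of $p_0^\ast\Phi$, contrary to Proposition~\ref{prop:relative}. This proves the claim.

The orbit $V_\C\,y$ is therefore open in $Q_\C/C_\C$. It is also closed, being an orbit of a unipotent group on an affine variety. So $V_\C$ is transitive on $Q_\C/C_\C$, and $T_\C C_\C=T_\C Q^+_\C$. In the same way $T_\C C_\C=T_\C Q^-_\C$. The double coset $T_\C C_\C$ is thus right-invariant under $Q^+_\C$ and $Q^-_\C$, which generate an open subgroup of $G_\C$. Hence it is open and contains the identity component.
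\end{proof}

Now assume the hypotheses of Theorem~\ref{thm:main}~(1) on $\fl$ and $\fj$. Let $\fa\subset\fl$ be a maximal split abelian subalgebra, and choose $a\in\fa$ with $\z_\g(a)=\z_\g(\fa)$. The subalgebra generated by $\fu^+$ and $\fu^-$ is an ideal of $\g$. It meets $\fl$ nontrivially and lies in $\fj$, so it equals $\fj$.

\begin{lem}\label{lem:large}
For this choice of $a$, the conclusion of Proposition~\ref{prop:transitive} implies $\fj\subset\ft$.
\end{lem}

\begin{proof}
Let $\g_1$ be the sum of the simple factors of $\g/\operatorname{rad}\g$ to which $\fl$ projects nontrivially. Thus $\g_1=\fj/\operatorname{rad}\fj$. Let $G_1$ be the complex adjoint group of $\g_{1,\C}$ and $X$ its flag variety defined by $a$. In each simple factor of $G_1$, the image of $\fa$ spans a central subalgebra of dimension at least two in the Levi subalgebra. So each factor of $X$ has Picard number at least two, and $\Aut_0(X)=G_1$ by Fact~\ref{fact:Dem}.

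The image $T_1\subset G_1$ of the identity component of $T_\C$ is transitive on $X$, since all its orbits are open. Its radical has a fixed point, hence acts trivially, hence is trivial. So $X$ is the product of flag varieties $X_i$ of the simple factors of $T_1$, and $G_1=\prod\Aut_0(X_i)$. By Fact~\ref{fact:Dem}, each $\Aut_0(X_i)$ is a simple factor of $G_1$. Then $X_i$ is the corresponding factor of $X$ and has Picard number at least two. A second application of Fact~\ref{fact:Dem} gives $T_1=G_1$.

Consequently $\ft$ has a semisimple subalgebra $\ft'$ mapping isomorphically onto $\g_1$. Its simple factors have real rank at least two, so its image in $\g/\fj$ vanishes. Thus $\ft'$ is a Levi subalgebra of $\fj$. By Malcev's theorem, $\Ad(g)\fl\subset\ft'$ for some $g\in J$. Now $\ft$ contains $\Ad(g)a$, and $\ft+\Ad(g)\fc=\g$. It follows that $\ft$ contains $\Ad(g)\fu^\pm$, and therefore $\fj$.
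\end{proof}

\section[Proof of Theorem 1.2 (1)]{Proof of Theorem~\ref{thm:main} (1)}

We assume that $M$ exists and show that $H\cap J$ is compact. The simply connected group $L$ with Lie algebra $\fl$ acts on $P$ and on $M$, and preserves the volume of $M$. For a homomorphism $\sigma:\fl\to\h$, put
\[
\fl_\sigma=\{Z+\sigma(Z):Z\in\fl\},\qquad \g^\sigma=\z_\g(\fl_\sigma).
\]
The subalgebra $\fl_\sigma\cong\fl$ generates the action $x\mapsto xl\sigma(l)$ of $L$ on $P$. We call this the action of $L_\sigma$. It covers the action of $L$ on $M$. An $\s$-leaf is \emph{$\sigma$-periodic} if $\s$ is unimodular and contains $\fl_\sigma$, the leaf has finite volume, and $L_\sigma$ is ergodic on it.

Fix a nonzero nilpotent $Z_0\in\fl$ and write $u_t=\exp t(Z_0+\sigma(Z_0))$. By the Mautner phenomenon \cite{Moo}, an ergodic $L_\sigma$-invariant probability measure $\mu$ on $P$ is ergodic for $u_t$. A point is \emph{generic} for $\mu$ if the averages of every $f\in C_c(P)$ along its forward $u_t$-orbit converge to $\int f\,d\mu$.

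The next proposition is Ratner's theorem \cite{Rat} for semisimple groups, except that $G$ does not act on $P$. We follow Einsiedler's proof \cite{Ein} and check that only small translations are needed.

\begin{prop}\label{prop:Ratner}
Every ergodic $L_\sigma$-invariant probability measure $\mu$ on $P$ is the normalized volume of a $\sigma$-periodic leaf.
\end{prop}

\begin{proof}
Let $\s$ be the set of $Z\in\g$ such that $\int Zf\,d\mu=0$ for all $f\in C_c^\infty(P)$. It is a subalgebra containing $\fl_\sigma$. Choose an $\fl_\sigma$-invariant complement $\m$ of $\s$. In a small box with coordinates $p\exp(Y)s$, where $Y\in\m$ and $s\in S$, the measure $\mu$ is the product of a measure $\nu$ in $Y$ and the right Haar measure in $s$.

Suppose that $\nu$ has an atom in some box. Then an $\s$-leaf has positive measure, and hence full measure. On this leaf $\mu$ has a smooth positive density with respect to the volume. Since $L_\sigma$ preserves both measures, the density is constant. So the left and right Haar measures of $S$ agree, and the leaf is $\sigma$-periodic.

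We now suppose that no $\nu$ has an atom and derive a contradiction. Let $K$ be a compact set of generic points with $\mu(K)>0.9$. There are $t_0$ and a set $K'\subset K$ of positive measure with the following property: for all $t\geq t_0$, the orbit of each point of $K'$ spends at least $0.9t$ of the time interval $[0,t]$ in $K$.

Take a box meeting $K'$ in positive measure. As $\nu$ has no atom, Lusin's theorem gives $Y_n\to Y$, with $Y_n\neq Y$, such that the slice of $K'$ at $Y$ has positive Haar measure and the slices at $Y_n$ converge to it in $L^1$. Sliding from the plaque at $Y$ to the plaque at $Y_n$ along the transversals $x\exp\m$ is a map that tends to the identity in $C^1$ in the coordinate $s$. We thus obtain
\[
x_n\in K',\qquad x_n\exp Z_n\in K',\qquad 0\neq Z_n\in\m,\qquad Z_n\to0 .
\]

We claim that for every small $\delta>0$ there are $x\in K$ and a $u_t$-fixed $Z\in\m$ with $0<|Z|\leq\delta$ and $x\exp Z\in K$. This is clear if infinitely many $Z_n$ are fixed. Otherwise, let $t_n\to\infty$ be the first positive time at which $|\Ad(u_t)^{-1}Z_n|=\delta$. The polynomials $q_n(r)=\Ad(u_{rt_n})^{-1}Z_n$ have bounded degree and supremum norm $\delta$ on $[0,1]$. Along a subsequence they converge to a polynomial $q\neq0$. Its values are fixed by $u_t$, since $\Ad(u_t)^{-1}q_n(r)=q_n(r+t/t_n)$. By \eqref{eq:comm}, the set of $r\in[0,1]$ for which $x_nu_{rt_n}$ and $(x_nu_{rt_n})\exp q_n(r)$ both lie in $K$ has measure at least $0.8$. Choosing such an $r$ away from the zeros of $q$ and passing to a limit proves the claim.

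Let $f\in C_c^\infty(P)$. For small $Z$, the function $f_Z(p)=f(p\exp Z)$, extended by zero, lies in $C_c^\infty(P)$. For $x$ and $Z$ as in the claim we have $f((x\exp Z)u_t)=f_Z(xu_t)$. Genericity gives $\int f_Z\,d\mu=\int f\,d\mu$. Let $\delta\to0$ along a sequence for which $Z/|Z|$ converges, say to $Z_\infty$. Then $\int Z_\infty f\,d\mu=0$ for every $f$. So $Z_\infty$ is a unit vector in $\s\cap\m$, which is absurd.
\end{proof}

\begin{lem}\label{lem:leaves}
Let $\s$ be unimodular, and let $\cO$ be an $\s$-leaf of finite volume with respect to $w$.

\textup{(1)} Every element of $\s\cap\h$ generates a relatively compact subgroup of $H$. In particular $\s\cap\h$ has no nonzero nilpotent element.

\textup{(2)} Suppose that $\cO$ is $\sigma$-periodic, that $x\in\cO$ and $Z\in\g^\sigma$, and that $x'=x\exp Z$ is defined. Then the $\Ad(\exp Z)^{-1}\s$-leaf $\cO'$ through $x'$ is $\sigma$-periodic. Its volume with respect to $\Ad(\exp Z)^{-1}w$ equals that of $\cO$. If $x$ is generic for $\cO$, then $x'$ is generic for $\cO'$.
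\end{lem}

\begin{proof}
(1) The flow of such an element preserves $\cO$ and its volume, so it has a recurrent point. The assertion follows because $H$ acts properly on $P$.

(2) Let $\mu$ be the normalized volume of $\cO$ and $\tau$ the time-one map of $Z$. By \eqref{eq:comm}, $\tau$ commutes with $L_\sigma$ and its domain is invariant. This domain is open and contains $x$, so it has full $\mu$-measure. By Proposition~\ref{prop:Ratner}, $\tau_\ast\mu$ is the normalized volume of a $\sigma$-periodic leaf. On a small plaque of $\cO'$ around $x'$, the measure $\tau_\ast\mu$ is the volume divided by $\operatorname{vol}(\cO)$. Hence that leaf is $\cO'$, and $\operatorname{vol}(\cO')=\operatorname{vol}(\cO)$. Finally, $\tau$ commutes with $u_t$ and is continuous on an open set of full measure, so it preserves genericity.
\end{proof}

\begin{lem}\label{lem:exist}
There are $\sigma$ and a $\sigma$-periodic $\s$-leaf such that $\s+\g^\sigma+\h=\g$.
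\end{lem}

\begin{proof}
We first show that every $L$-ergodic component $\mu_0$ of the volume of $M$ is the projection of the measure on some periodic leaf. Let $H^+\supset H$ be the full group of real points, and $P^+=P\times_HH^+$. A Borel section of $P$ with relatively compact image defines a cocycle to which Fact~\ref{fact:FM} applies. We obtain $\sigma$, a compact group $K_0\subset H^+$ centralizing $\sigma(L)$, and a measurable section $\phi$ of $P^+$ with $\phi(m)l\sigma(l)\in\phi(ml)K_0$. The image of $\mu_0\otimes dk$ under $(m,k)\mapsto\phi(m)k$ is then $L_\sigma$-invariant. Almost every ergodic component of it projects to $\mu_0$ and lives on one component $Ph$ of $P^+$. Translate by $h^{-1}$, which conjugates $\sigma$, and apply Proposition~\ref{prop:Ratner}.

It now suffices to show that the periodic leaves with $\s+\g^\sigma+\h\neq\g$ all project into a single null subset of $M$. Let $\cO$ be such a leaf and $\tilde\cO\subset\tilde P$ a leaf above it. Let $T$ be the Zariski closure of the image under $\rho$ of the stabilizer of $\tilde\cO$. Then $D$ induces an $L_\sigma$-equivariant map $\cO\to T\bs G$. By Chevalley's theorem $T\bs G$ embeds equivariantly in a projective space, where every unipotent orbit converges to a fixed point. Poincar\'e recurrence and continuity show that the image of $\cO$ is fixed by $L_\sigma$. In other words,
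\[
D(\tilde\cO)\subset\mathcal W:=\{g\in G:\Ad(g)\fl_\sigma\subset\ft\}.
\]

By Fact~\ref{fact:rigid}, $\mathcal W$ is a submanifold whose tangent space at $g$ is the left translate of $\Ad(g)^{-1}\ft+\g^\sigma$. For $g\in D(\tilde\cO)$, the algebra $\Ad(g)^{-1}\ft$ lies in the algebraic hull $\bar\s$ of $\s$. Since $[\bar\s,\bar\s]=[\s,\s]$, we have $\bar\s\subset\s+\g^\sigma$. Hence $D(\tilde\cO)$ consists of critical points of $\mathcal W\to G/H$.

By Sard's theorem the critical values form a null set. This set depends only on $\ft$ and on the $H$-conjugacy class of $\sigma$. There are countably many such classes, by Fact~\ref{fact:rigid}. There are countably many $\ft$, because all the groups $T$ are defined over the countable field generated by the matrix entries of $\rho(\pi_1(M))$.
\end{proof}

Fix $\sigma$ and an $\s_0$-leaf $\cO_0$ as in Lemma~\ref{lem:exist}. Choose $w_0\in\Lambda^{\dim\s_0}\s_0$ so that $\cO_0$ has volume one. After a left translation, $D$ takes the value $1$ at some point above $\cO_0$. From now on $T$ is the stabilizer of $w_0$ in $G$. It is algebraic, and $\s_0\subset\ft$ because $\s_0$ is unimodular. Let $\hat M\to M$ be the cover corresponding to $\rho^{-1}(T)$, and $\hat P\to\hat M$ the pullback of $P$. The functions
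\[
w(x)=\Ad(D(x))^{-1}w_0,\qquad \s(x)=\Ad(D(x))^{-1}\s_0
\]
descend to $\hat P$, and $w$ separates the points of each fibre of $\hat P\to P$.

The subalgebras $\s(x)$ define a foliation of $\hat P$, pulled back from the right cosets of $S_0$ in $G$. The function $w$ is constant on its leaves. So the leaf through $x$ projects bijectively onto an $\s(x)$-leaf $\cO(x)\subset P$. Let $v(x)\in(0,\infty]$ be the volume of $\cO(x)$ with respect to $w(x)$. The function $v$ is $H$-invariant. It is lower semicontinuous, because finitely many disjoint compact pieces of plaques in one leaf can be pushed to all nearby leaves.

\begin{prop}\label{prop:cover}
The manifold $\hat M$ is compact, and $\s(x)+\q^\pm=\g$ for all $x\in\hat P$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of $x\in\hat P$ such that $\cO(x)$ is $\sigma$-periodic, $v(x)=1$, and $\s(x)\cong\s_0$ as $\fl_\sigma$-modules. It is a nonempty union of leaves. It is stable under the centralizer of $\sigma(\fl)$ in $H$. By Lemma~\ref{lem:leaves}~(2), it is also stable under $x\mapsto x\exp Z$ for $Z\in\g^\sigma$, wherever this is defined.

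\emph{Step 1: $\Omega H$ is open.}
For an $\fl_\sigma$-module $V$, let $V'$ be the sum of its nontrivial irreducible submodules. A nonzero submodule of $\g'$ contains a vector of nonzero weight, and such a vector is nilpotent. So by Lemma~\ref{lem:leaves}~(1), the map $\s(x)'\to(\g/\h)'$ is injective for $x\in\Omega$. The map $\s_0'\to(\g/\h)'$ is surjective. Comparing dimensions gives
\begin{equation}\label{eq:transverse}
\s(x)+\g^\sigma+\h=\g\qquad(x\in\Omega).
\end{equation}
Thus the points $(x\exp W\exp Z)h$, with $W\in\s(x)$ and $Z\in\g^\sigma$ small and $h\in H$, fill a neighbourhood of $x$. They all lie in $\Omega H$.

\emph{Step 2: $\Omega H$ is closed.}
Let $x_nh_n\to y$ with $x_n\in\Omega$ and $h_n\in H$. Then $v(y)\leq1$. Put $\sigma_n=\Ad(h_n)^{-1}\circ\sigma$, so that $\fl_{\sigma_n}\subset\s(x_nh_n)$. Suppose that $\|\sigma_n\|\to\infty$ along a subsequence. A limit of $\sigma_n/\|\sigma_n\|$ is then a nonzero linear map $\fl\to\s(y)\cap\h$. Its values are nilpotent, since the eigenvalues of the matrix $\sigma_n(Z)$ do not depend on $n$. This contradicts Lemma~\ref{lem:leaves}~(1).

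We may therefore assume that $\sigma_n$ converges. By Fact~\ref{fact:rigid}, there is a convergent sequence $k_n\in H$ with $\Ad(k_n)\circ\sigma_n=\sigma$ for large $n$. Then $h_nk_n^{-1}$ centralizes $\sigma(\fl)$. So the points $x_n'=x_nh_nk_n^{-1}$ lie in $\Omega$, and they converge to a point $x\in yH$. In particular $\fl_\sigma\subset\s(x)$.

Write $x_n'=xg_n$ with $g_n\to1$ in $G$. The homomorphisms $\Ad(g_n):\fl_\sigma\to\s(x)$ converge to the inclusion. By Fact~\ref{fact:rigid}, $g_n=\exp W_n\exp Z_n$ with $W_n\to0$ in $\s(x)$ and $Z_n\to0$ in $\g^\sigma$. Hence $x\exp W_n=x_n'\exp(-Z_n)\in\Omega$, and so $x\in\Omega$. As $\hat P$ is connected, Steps 1 and 2 give $\Omega H=\hat P$.

\emph{Step 3: $\hat M\to M$ has degree at most two.}
Call $x\in\Omega$ \emph{typical} if its image in $P$ is generic for $\cO(x)$. Let $x\in\Omega$. By Lemma~\ref{lem:leaves}~(2), $x\exp W\exp Z$ is typical for almost every small $W\in\s(x)$ and every small $Z\in\g^\sigma$. By \eqref{eq:transverse}, this parametrization is a submersion into $\hat M$. So almost every point of $\hat M$ has a typical lift. Since the cover is countable, some $m\in M$ has typical lifts for all its preimages.

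Let $x,x'$ be two such lifts, with images $p$ and $p'=ph$ in $P$. Then
\[
p'u_t=(pu_t)h_t,\qquad h_t=\exp(-t\sigma(Z_0))\,h\exp(t\sigma(Z_0)).
\]
There is a compact set in which each of the two orbits spends more than half of its time. As $H$ acts properly, $h_t$ is bounded on an unbounded set of times. But $h_t$ is polynomial in $t$, so it is constant. By genericity, $h$ carries the measure on $\cO(x)$ to the measure on $\cO(x')$. Both leaves have volume one, so $w(x'h^{-1})=\pm w(x)$. The points $x'h^{-1}$ and $x$ both lie over $p$, and $w$ separates such points. Hence $m$ has at most two preimages.

\emph{Step 4: $\s(x)+\q^\pm=\g$.}
Since $H$ preserves $\q^\pm$, we may assume that $x\in\Omega$. Let $\xi\in\g^\ast$ vanish on $\s(x)+\q^+$. By \eqref{eq:transverse}, $\g/(\s(x)+\h)$ is a trivial $\fl_\sigma$-module, so $\xi$ is fixed by $l\sigma(l)$ for all $l\in L$. As $\sigma(l)$ preserves $\q^+$, the form $\xi$ vanishes on the $L$-submodule $\sum_l\Ad(l)\q^+$. On the quotient of $\g$ by this submodule, $a\in\fl$ has only negative eigenvalues and has trace zero. So the quotient vanishes and $\xi=0$. The proof for $\q^-$ is the same.
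\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} \textup{(1)}]
By Proposition~\ref{prop:cover}, we can apply Proposition~\ref{prop:transitive} to $\hat M$ and $T$. Lemma~\ref{lem:large} gives $\fj\subset\ft$, so $\fj$ normalizes $\s_0$. Hence $\fl=[\fl,\fl_\sigma]\subset\s_0$, and then $\fu^\pm=[a,\fu^\pm]\subset\s_0$. Thus $\fj\subset\s_0$. By Lemma~\ref{lem:leaves}~(1), every one-parameter subgroup of $H\cap J$ is relatively compact. Since $\fj$ is perfect, $J$ is a real algebraic group, and $H\cap J$ has finitely many components. So $H\cap J$ is compact.
\end{proof}

\section[Proof of Theorem 1.2 (2)]{Proof of Theorem~\ref{thm:main} (2)}

The argument is a form of Ledrappier's invariance principle \cite{Led}. We use the following facts about a $C^2$ diffeomorphism $f$ of a compact manifold preserving a probability measure $\mu$.
\begin{itemize}
\item The entropy $h_\mu(f)$ is at most the integral of the sum of the positive Lyapunov exponents \cite{Rue}. Equality holds if $\mu$ is smooth \cite{Pes}.
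\item If equality holds, the conditional measures of $\mu$ on unstable manifolds are absolutely continuous. Their densities satisfy $\varrho(y')/\varrho(y)=\prod_{i\geq1}J^u(f^{-i}y)/J^u(f^{-i}y')$, where $J^u$ is the unstable Jacobian \cite[Th.~A, Cor.~6.1.4]{LY}.
\item If a $C^2$ diffeomorphism $f'$ commutes with $f$ and preserves $\mu$, then $h_\mu(ff')\leq h_\mu(f)+h_\mu(f')$ \cite{Hu}.
\end{itemize}

Assume that $M$ exists. Let $\fa\subset\z_\g(\h)$ be the Lie algebra of a split torus of dimension greater than $\rank_\R H$. It acts on $P$ and $M$ and preserves the volume of $M$. Write $f_a$ for the time-one map of $a\in\fa$. Almost every $\fa$-ergodic component of the volume satisfies the entropy equality for all $a$ in a countable dense subset of $\fa$. Fix such a component $\mu_0$. Both sides of the equality are subadditive in $a$ and $O(|a|)$, hence continuous. So the equality holds for every $a\in\fa$.

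Let $B=(K_B\times A_H)\ltimes N_B$ be a minimal parabolic subgroup of $H$. Here $K_B$ is compact, $N_B$ is unipotent, and $A_H$ is a connected split torus of dimension $\rank_\R H$. The group $H$ is unimodular and the flag manifold $H/B$ has positive dimension, so $B$ is not unimodular. The manifold $F=P/B$ is compact. It therefore carries an ergodic $\fa$-invariant probability measure $\mu$ projecting to $\mu_0$.

A trivialization of the principal $A_H$-bundle $P/K_BN_B\to F$ gives a smooth cocycle $\kappa:\fa\times F\to\fa_H$. The map $a\mapsto\int\kappa(a,y)\,d\mu(y)$ is linear, so it vanishes at some $a\neq0$. The Birkhoff averages of $\kappa(a,\cdot)$ under $f_a$ are $\fa$-invariant, so they vanish almost everywhere. In any algebraic representation, $B$ is block triangular with conformal diagonal blocks whose dilation factors depend only on the $A_H$-component. Hence the $B$-valued cocycle over $f_a^{\pm n}$ grows subexponentially along almost every orbit.

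On $P$ the derivative of $f_a$ is $\Ad(\exp a)^{-1}$. It follows that the positive exponents of $f_a$, both on $(F,\mu)$ and on $(M,\mu_0)$, are the eigenvalues of $-\ad a$ on $\fu^-$. Since $h_\mu(f_a)\geq h_{\mu_0}(f_a)$, the entropy equality holds for $\mu$.

Let $x\in P$ lie over a point where the backward averages of $\kappa$ vanish. By \eqref{eq:comm}, $x\exp Z$ is defined for all $Z\in\fu^-$, and its image in $F$ is exponentially asymptotic in the past to that of $x$. The backward averages are constant on unstable manifolds. So almost every unstable manifold in $F$ is the image of an orbit $xU^-$. The map $f_a$ multiplies the Haar measures on these orbits by constants. The product formula then shows that the conditional measures of $\mu$ are the Haar measures.

Define a Radon measure on $P$ by $\tilde\mu(\psi)=\int_F\int_B\psi(xb)\,db\,d\mu$, where $db$ is a left Haar measure. In local coordinates $(p,u,b)\mapsto pub$, with $p$ in a transversal, $\tilde\mu$ is a product with Haar measure in $u\in U^-$. Since $B$ normalizes $U^-$, we obtain $\int Z\psi\,d\tilde\mu=0$ for all $Z\in\fu^-$ and $\psi\in C_c^\infty(P)$. Replacing $a$ by $-a$ gives the same for $\fu^+$.

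As $\g$ is simple, $\fu^+$ and $\fu^-$ generate $\g$. So $\tilde\mu$ is a multiple of the volume of $P$ induced by the bi-invariant Haar measure of $G$, and is therefore $B$-invariant. But by construction $B$ rescales $\tilde\mu$ by its modular function, which is nontrivial. This contradiction completes the proof. \qed

\section{Relation with earlier results}

Both parts of \cite[Th.~1.2]{Mor} are contained in the case $T=G$, $E=G/K_H$ of Proposition~\ref{prop:relative}. From the action of the normalizer of $H$, that theorem extracts the condition that it be trace-free \cite[Prop.~4.1]{Mor}. For a semisimple centralizer this condition is empty.

Theorem~\ref{thm:main} does go beyond Morita's criterion. For $G/H=SL(n,\R)/SL(m,\R)$, the complexification of the map $H^N(\g,\h;\R)\to H^N(\g;\R)$ is the injection
\[
0\neq H^N(SU(n)/SU(m);\C)\to H^N(SU(n);\C).
\]
It factors through the cohomology relative to $\fk_H$. So the volume class survives, and neither part of \cite[Th.~1.2]{Mor} applies.

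Labourie, Mozes and Zimmer \cite{LMZ} treat locally modelled manifolds with a higher-rank centralizer, under hypotheses that restrict the possible homomorphisms $\sigma$. For $SL(n,\R)/SL(m,\R)$ their result covers the range $n-3\geq m\geq2$ with $n\geq2m$; see the summaries in \cite[\S1]{Mor17} and \cite{Con13}. Theorem~\ref{thm:main}~(1) puts no restriction on $\sigma$.

For Clifford--Klein forms, the range $n-3\geq m\geq 2$ is due to Labourie--Zimmer \cite{LZ}, and Constantine \cite{Con} treated a large class of spaces with higher-rank centralizer. Shalom \cite{Sha} excluded compact Clifford--Klein forms of $SL(n,\R)/SL(2,\R)$ for $n\geq4$. All $n>m\geq2$ are now excluded by Kassel--Morita--Tholozan \cite{KMT} together with Kassel--Tholozan \cite{KT}. None of these results covers incomplete structures.

Constantine also notes in \cite{Con} that the centralizer flow on a compact Clifford--Klein form of $SL(n,\R)/SL(n-1,\R)$ would have nonzero Lyapunov exponents. Section~5 proves a local statement of this kind. Proposition~\ref{prop:transitive} is analogous to the theorem of Goldman and Hirsch \cite{GH} on the algebraic hull of the holonomy of a compact affine manifold with parallel volume.

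\section{Examples (1): nonreductive Lie groups}

The first example complements \cite[Ex.~6.1]{Mor}, where $G$ has to be nonunimodular.

\begin{ex}
Let $G=G'\ltimes R$ be real algebraic, with $G'$ simple and $R$ solvable. Let $H\subset G'$ be a noncompact unimodular real algebraic subgroup such that $\z_{\g'}(\h)$ contains a simple subalgebra of real rank at least two. Then no compact manifold is locally modelled on $G/H$.
\end{ex}

\begin{proof}
The algebra $\h\subset\g'$ acts trace-freely on $\g$ and on $\h$. Also $\fj\supset\g'$, so $\g/\fj$ is solvable and $H\cap J$ is noncompact. Theorem~\ref{thm:main}~(1) applies.
\end{proof}

\begin{ex}
Let $G=SL(n,\R)\ltimes\R^n$, and let $H$ be a noncompact unimodular real algebraic subgroup of $SL(n-3,\R)\ltimes\R^{n-3}$. Then no compact manifold is locally modelled on $G/H$.
\end{ex}

\begin{proof}
The complementary block $\fl=\mathfrak{sl}(3,\R)$ centralizes $\h$ and generates $\g$ as an ideal.
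\end{proof}

\section{Examples (2): reductive Lie groups}

\begin{ex}
Let $G$ and $H'$ be as in the table, with the block embeddings. Let $H$ be any noncompact unimodular real algebraic subgroup of $H'$, reductive or not. Then no compact manifold is locally modelled on $G/H$.
\begin{center}
\begin{tabular}{lll}
$G$ & $H'$ & conditions\\ \hline
$SL(n,\K)$ & $SL(m,\K)$ & $\K=\R,\C,\mathbb H$; \ $n-m\geq3$\\
$Sp(2n,\K)$ & $Sp(2m,\K)$ & $\K=\R,\C$; \ $n-m\geq2$\\
$SO(n,\C)$ & $SO(m,\C)$ & $n-m\geq5$\\
$SO^\ast(2n)$ & $SO^\ast(2m)$ & $n-m\geq4$\\
$SO(p+r,q+s)$ & $SO(p,q)$ & $r,s\geq2$, \ $r+s\geq5$\\
$SU(p+r,q+s)$ & $SU(p,q)$ & $r,s\geq2$\\
$Sp(p+r,q+s)$ & $Sp(p,q)$ & $r,s\geq2$
\end{tabular}
\end{center}
\end{ex}

\begin{proof}
In each case the complementary block is simple of real rank at least two. Apply Theorem~\ref{thm:main}~(1).
\end{proof}

\begin{ex}
Let $H\subset SL(n,\R)$ be a connected noncompact semisimple subgroup. If $\R^n$ is a direct sum of at least $\rank_\R H+2$ irreducible $H$-modules, then no compact manifold is locally modelled on $SL(n,\R)/H$.
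\end{ex}

\begin{proof}
The matrices of determinant one that act by positive scalars on the summands form a split torus of dimension greater than $\rank_\R H$. This torus centralizes $H$. Apply Theorem~\ref{thm:main}~(2).
\end{proof}

The last example includes $SL(4,\R)/SL(2,\R)$, as well as spaces for which $Z_G(H)$ is abelian.

\end{document}
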